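\documentclass[aps,prb,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Periodic systems at the upper critical dimension:\\ a $\log\log$ bound for arbitrary disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pinned periodic media at their upper critical dimension are examined without replicas and without an expansion in the disorder. We treat local elasticity in $d=4$, Coulomb elasticity in $d=2$, and the $d=3$ vortex lattice over the range of scales where its tilt modulus is dispersive. In each case we prove that the mean square relative displacement grows no faster than $\log\log x$. This holds for any number of components, any temperature and any strength of pinning, with a prefactor independent of temperature and disorder. The proof rests on an exact inequality between the pinning forces at different scales, which takes the place of the functional renormalization group flow. It shows that the renormalized pinning force always flows to zero.
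\end{abstract}

\maketitle

\section{Introduction}

Impurities distort vortex lattices, charge density waves and other periodic elastic media at all length scales. Larkin showed that below four dimensions this destroys perfect translational order \cite{larkin}. Periodicity, however, slows the growth of the distortions. Scaling arguments \cite{nattermann}, the Gaussian variational method (GVM) and the functional renormalization group (FRG) \cite{fisher} lead to logarithmic displacements for $2<d<4$, the hallmark of the Bragg glass \cite{GL}.

Chitra, Giamarchi and Le Doussal \cite{CGL} considered the upper critical dimension $D_c$ itself. It equals $4$ for local elasticity, $2$ for a charge density wave with Coulomb forces, and $3$ for a vortex lattice with a dispersive tilt modulus. They predicted that in all three cases the displacement correlation function behaves as
\begin{equation}\label{cgl}
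\tilde B(x)\simeq \frac{b}{K_0^2}\,\ln\ln |x| ,
\end{equation}
where $K_0$ is the shortest reciprocal lattice vector. The GVM gave $b=2$. The one-loop FRG, which they applied to a single component, gave $b\simeq2.19$.

The FRG has since been carried to two and three loops \cite{twoloop,threeloop} and to higher cumulants \cite{FLW}. It has been applied to the triangular lattice, where the amplitude depends on the elastic moduli \cite{EBN}, and to dispersive moduli \cite{KGB}. All these calculations expand around weak disorder. They cannot tell whether a strongly pinned system ever reaches weak coupling, or flows instead to a fixed point with a faster growth of $\tilde B$.

Much less is known rigorously. Arguments of the Aizenman--Wehr type \cite{AW,DHP} exclude long range order in related spin models, but do not limit the size of the distortions. The best upper bound known to us is that of Dembin, Elboim, Hadas and Peled \cite{DEHP}, which covers periodic disorder. For the ground state with nearest neighbour elasticity in a four-dimensional box of side $L$, with zero boundary values, they show that the mean of $|u|$ is $O(\ln L)$. On the scale of $\tilde B$ this is $\ln^2L$, far above (\ref{cgl}).

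Here we prove that
\begin{equation}\label{intro}
\tilde B(x)\le CT+C\ln\ln|x|
\end{equation}
at large distance in all three systems. The temperature $T$, the disorder and the number of components are arbitrary, and $C$ depends on neither $T$ nor the disorder. The growth law (\ref{cgl}) is thus a ceiling that no amount of pinning can exceed. We prove the upper bound only, and do not determine the prefactor.

Several ingredients come from earlier work. The statistical tilt symmetry \cite{STS} and the resulting one-sided bound on the free energy also underlie Refs.~\cite{AW,DEHP}. Random translations of the disorder have recently been used to study energy fluctuations of interfaces \cite{Su}. Measuring the renormalized disorder through the pinning force follows Refs.~\cite{LD,MLW}. We also use an $L^1$ heat kernel estimate of the kind found in Ref.~\cite{ledoux}, and a decomposition of charges into clusters familiar from the Coulomb gas \cite{FS}. The new element is the flow inequality (\ref{flow}).

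Section~\ref{sec:gen} defines the model, proves the flow inequality and applies it in $d=4$. Section~\ref{sec:phys} treats the charge density wave and the vortex lattice and discusses the consequences. We conclude in Section~\ref{sec:conc}. The momentum sums for the vortex lattice are done in the Appendix.

\section{Elastic systems at the upper critical dimension}\label{sec:gen}

\subsection{The model}

Each site of the periodic lattice $\Lambda=(\mathbb Z/L\mathbb Z)^d$ carries a displacement $u_x\in\mathbb R^N$. With $(u,v)=\sum_xu_x\cdot v_x$, the Hamiltonian is
\begin{equation}\label{ham}
\mathcal H=\tfrac12(u,Au)+\sum_xV_x(u_x-\theta_x).
\end{equation}
The potentials $V_x$ are continuous and periodic under a Bravais lattice $\mathcal L\subset\mathbb R^N$. They may all be equal, or be random with any joint law invariant under translations of $\Lambda$. The phases $\theta_x$ are uniform on $\mathbb R^N/\mathcal L$, and independent of each other and of $V$. A random shift does not change the law of a stationary potential. Hence (\ref{ham}) includes the Gaussian disorder whose replicated form is the cosine Hamiltonian of Ref.~\cite{CGL}, with any number of harmonics.

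We choose units in which the shortest nonzero vector of the reciprocal lattice $\mathcal L^*$ has length $K_0=1$. The disorder average is denoted by $\E$. We measure the strength of the disorder by
\begin{equation}
W=\min\{1,\ \E(\mathrm{Lip}\,V_0)^2\},
\end{equation}
where $\mathrm{Lip}$ is the Lipschitz constant, possibly infinite.

The elastic operator $A$ is real, symmetric and translation invariant. Its symbol is an $N\times N$ matrix with $A_-\,a(q)\le A(q)\le A_+\,a(q)$ for $q\in[-\pi,\pi]^d$. Here $A_\pm$ are positive constants and $a$ is one of
\begin{equation}\label{cases}
\begin{array}{lll}
\text{(I)} & d=4, & a(q)=|q|^2,\\[2pt]
\text{(II)} & d=2, & a(q)=|q|,\\[2pt]
\text{(III)} & d=3, & a(q)=|p|^2+\dfrac{q_z^2}{\mu^2+|q|^2},\qquad q=(p,q_z),\quad 0<\mu\le1 .
\end{array}
\end{equation}
Distances are measured with the metric $\rho(x)=\max_i|x_i|^{1/\beta_i}$, where $\beta=(1,1,2)$ in case III and all $\beta_i=1$ otherwise. We study
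\begin{equation}
\tilde B(x)=\E\langle|u_x-u_0|^2\rangle,\qquad |x_i|\le L/2 .
\end{equation}
The thermal average runs over configurations modulo uniform translations by $\mathcal L$. At $T=0$ it is the value in the ground state.

Throughout, $c$ and $C$ are positive constants that depend only on $N$, $\mathcal L$ and $A_\pm$. They do not depend on $T$, $L$, $\mu$ or the disorder. Our result is the following.

\medskip\noindent\textbf{Theorem.} \emph{In cases I and II, for all $T\ge0$, $L$ and $x$,
\begin{equation}\label{main}
\tilde B(x)\le CT+C\ln\Big(1+\sqrt{W\ln(2+\rho(x))}\Big).
\end{equation}
In case III the same bound holds whenever $L\ge\mu^{-2}$ and $\rho(x)\le1/\mu$.}
\medskip

Since $W\le1$, this contains (\ref{intro}).

\subsection{The pinning force}

Regard the free energy $F$ as a function of the phases, at fixed $V$. It is $\mathcal L$-periodic in each $\theta_x$. The substitution $v=u-\theta$ gives
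\begin{equation}
F(\theta)=\tfrac12(\theta,A\theta)-T\ln\int dv\,
\exp\Big\{-\frac1T\Big[(v,A\theta)+\tfrac12(v,Av)+\sum_xV_x(v_x)\Big]\Big\}.
\end{equation}
Differentiating,
\begin{equation}\label{hess}
f\equiv\nabla F=A\langle u\rangle,\qquad
\nabla^2F=A-\frac1T\,\mathrm{Cov}(Au)\le A ,
\end{equation}
where Cov is the thermal covariance. At $T=0$ the function $F-\frac12(\theta,A\theta)$ is a minimum of affine functions, hence still concave. It is then differentiable for almost every $\theta$, and there $f=Au$ in every ground state. At all temperatures,
\begin{equation}\label{semi}
F(\theta+\phi)\le F(\theta)+(\phi,f)+\tfrac12(\phi,A\phi).
\end{equation}

Take $\phi$ equal to $\pm R$ at the site $x$ and zero elsewhere, with $R$ a basis vector of $\mathcal L$. Periodicity and (\ref{semi}) give $|f_x\cdot R|\le C$, so $|f_x|\le C$. From (\ref{ham}) we also have $|f_x|\le\mathrm{Lip}\,V_x$. Therefore
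\begin{equation}
w\equiv\E|f_x|^2\le CW\le C .
\end{equation}

Let $\Delta(q)=\sum_xe^{-iqx}\,\E f_x\cdot f_0\ge0$ and $\int_q=L^{-d}\sum_q$, so that $\int_q\Delta=w$. The average of $\nabla^2F$ over the phases vanishes, so $\E\,\mathrm{Cov}(Au)=TA$. Separating the thermal and frozen parts of $u$, we obtain
\begin{equation}\label{Bq}
\tilde B(x)\le C\int_{q\ne0}|1-e^{iqx}|^2\Big[\frac{T}{a(q)}+\frac{\Delta(q)}{a(q)^2}\Big].
\end{equation}

To bound $\Delta$ we use only periodicity, translation invariance of the law of $F$, and (\ref{semi}). Convolution of $F$ with a narrow Gaussian preserves these properties, and $f$ converges in mean square as the width tends to zero. We may therefore assume that $F$ is smooth, with bounded derivatives.

Expand $F=\sum_nF_ne^{i(n,\theta)}$. Here $n$ assigns a ``charge'' $n_x\in\mathcal L^*$ to each site, and each charge either vanishes or has $|n_x|\ge1$. With $m_n=\E|F_n|^2$ for $n\ne0$,
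\begin{equation}
\E(\phi,f)^2=\sum_nm_n(n,\phi)^2,\qquad w=\sum_nm_n|n_x|^2 .
\end{equation}

A first estimate follows directly. Let $D_s=F(\theta+s\phi)-F(\theta)$ and $\|\phi\|_1=\sum_x|\phi_x|$. Since $|e^{iy}-1|^2\le2|y|$ and $|n_x|\le|n_x|^2$, we have $\E D_s^2\le2|s|w\|\phi\|_1$. By (\ref{semi}), for $s>0$,
\[
|(\phi,f)|\le\frac{|D_s|+|D_{-s}|}{s}+\frac s2(\phi,A\phi).
\]
Taking the mean square and optimizing over $s$ gives
\begin{equation}\label{apriori}
\E(\phi,f)^2\le C\big[w\,\|\phi\|_1\,(\phi,A\phi)\big]^{2/3}.
\end{equation}

Let $\mathcal R=\{q:|q_i|\le r_i\}$ with all $r_i\le1$. The Fej\'er kernel with transform $\prod_i(1-|q_i|/2r_i)_+$ is nonnegative and sums to one. Its transform is at least $2^{-d}$ on $\mathcal R$ and vanishes outside $2\mathcal R$. Using it in (\ref{apriori}) for each component, we find
\begin{equation}\label{fejer}
\int_{q\in\mathcal R}\Delta(q)\le C\Big[w\int_{q\in2\mathcal R}a(q)\Big]^{2/3}.
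\end{equation}
At $D_c$ this allows each octave of scales a bounded contribution to $\tilde B$. To obtain (\ref{main}) we must show that these contributions decay.

\subsection{An exact flow inequality}

Let $\Omega_k=\{x:0\le x_i<2^{k\beta_i}\}$. Its volume is $v_k=2^{kD}$ with $D=\sum_i\beta_i$. It is the disjoint union of $2^D$ translates of $\Omega_{k-1}$, which we call its children. Fix $J$ such that $\Omega_J$ fits in $\Lambda$. Suppose that for $k_0\le k\le J$, with $k_0$ a constant, we have scalar test functions $\psi_k$ such that
\begin{subequations}\label{test}
\begin{align}
&\psi_k(x)=0\quad\text{unless}\quad\tfrac14\le2^{-k\beta_i}x_i\le\tfrac34\ \text{ for all }i,\label{ta}\\
&|\psi_k|\le C,\qquad|\psi_k(x)-\psi_k(y)|\le C2^{-k}\rho(x-y),\qquad\sum_x\psi_k(x)^2\ge c\,v_k,\label{tb}\\
&\int_qa(q)\,|\hat\psi_k(q)|^2\le C\,v_k^{1/2}.\label{tc}
\end{align}
\end{subequations}
The last condition expresses marginality: the elastic energy of a box scales like the square root of its volume. The functions $\psi_k$ are constructed later for each case. We define the renormalized disorder at scale $2^k$ by
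\begin{equation}\label{gk}
g_k=\frac1{v_k}\,\E\Big|\sum_x\psi_k(x)f_x\Big|^2=\frac1{v_k}\int_q|\hat\psi_k|^2\Delta\ \le\ Cw^{2/3},
\end{equation}
where the bound is (\ref{apriori}).

We shall prove that there is a constant $l_0\ge k_0$ such that, for $l\ge l_0$ and $5l\le J$,
\begin{equation}\label{flow}
\sum_{k=5l}^{J}g_k^2\ \le\ \frac Cl\Big(w+\sum_{j=l+1}^{2l}g_j\Big).
\end{equation}
This plays the role of the integrated flow $dg/dl\le-cg^2$. For the FRG solution $g_l\propto1/l$, both sides are of order $1/l$.

The proof has four steps. We first perturb the phases with a small-scale noise whose effect is measured by the right side of (\ref{flow}). We then show that, because charges are quantized, this noise decorrelates the force at larger scales. Next we deduce that a large force on a box requires a large curvature of $F$ along the noise. Finally we bound the total curvature available to all scales together.

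\subsubsection{The noise}

Fix $l$, and let $\Gamma\ge8$ be a constant chosen in the next step. Let $\hat e_\alpha$ be the unit vectors of $\mathbb R^N$. To each site $z$ attach the fields
\begin{equation}\label{noise}
\sqrt{\frac\Gamma l}\;\delta_z\,\hat e_\alpha,\qquad
\sqrt{\frac{\Gamma}{l\,v_j}}\;\psi_j(\cdot-z)\,\hat e_\alpha\qquad(1\le\alpha\le N,\quad l<j\le2l).
\end{equation}
For a box $\Omega$, let $U_\Omega$ be the matrix whose columns $\xi_\sigma$ are the fields attached to the sites of $\Omega$. Put
\begin{equation}
Q_\Omega(n)=\sum_\sigma(n,\xi_\sigma)^2 .
\end{equation}
This form is additive over disjoint boxes. By translation invariance,
\begin{equation}\label{eta}
\sum_nm_nQ_\Omega(n)=|\Omega|\,\eta,\qquad\eta=\frac\Gamma l\Big(w+\sum_{j=l+1}^{2l}g_j\Big).
\end{equation}
Young's convolution inequality gives
\begin{equation}\label{kappa}
\|U_\Omega^TAU_\Omega\|\le\frac{C\Gamma}l\Big(1+\sum_{j=l+1}^{2l}\frac{\|\psi_j\|_1^2}{v_j}\Big)\le C v_{2l}\equiv\kappa .
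\end{equation}

Let $F_{\Omega,t}(\theta)$ be the average of $F(\theta+\sqrt t\,U_\Omega Y)$ over a standard Gaussian vector $Y$. This averaging multiplies $F_n$ by $e^{-tQ_\Omega(n)/2}$ and preserves $\nabla^2F\le A$. The curvature along the noise is the matrix
\begin{equation}
X_\Omega(t)=-U_\Omega^T\,\nabla^2F_{\Omega,t}\,U_\Omega .
\end{equation}
Let $\gamma_\Omega(t)$ be the positive part of its largest eigenvalue, and define
\begin{equation}
h_k(t)=\E\,\gamma_{\Omega_k}(t),\qquad H_k^2=\int_0^1dt\;t^{1/2}\,h_k(t)^2 .
\end{equation}

\subsubsection{Charge quantization}

We claim that $\Gamma$ and $l_0$ can be chosen so that, for $l\ge l_0$ and $5l\le k\le J$,
\begin{equation}\label{gap}
Q_{\Omega_k}(n)<1\quad\Longrightarrow\quad
\Big|\sum_x\psi_k(x)\,n_x\Big|^2\le2^{-k}\sum_{x\in\Omega_k}|n_x|^2 .
\end{equation}

Assume $Q_{\Omega_k}(n)<1$, and let $Z$ be the set of sites of $\Omega_k$ with $n_x\neq0$. The single-site fields in (\ref{noise}) give
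\begin{equation}\label{few}
|Z|\le\sum_{x\in Z}|n_x|\le\sum_{x\in Z}|n_x|^2<l/\Gamma .
\end{equation}
Join two points of $Z$ when their $\rho$-distance is at most $2^j$, and call the connected components $j$-clusters. A $2l$-cluster has diameter at most $l4^l$.

Suppose first that every $2l$-cluster meeting the support of $\psi_k$ has total charge zero. We may then subtract a constant from $\psi_k$ on each of these clusters. By (\ref{tb}) and (\ref{few}),
\[
\Big|\sum_x\psi_k(x)n_x\Big|^2\le C\,4^{-k}\,l^3\,16^l\sum_{x\in Z}|n_x|^2 .
\]
For $k\ge5l$ the prefactor is at most $Cl^32^{-l}2^{-k}$. This proves (\ref{gap}) if $l_0$ is large.

It remains to exclude a charged $2l$-cluster meeting the support of $\psi_k$. Such a cluster contains a charged $(2l-1)$-cluster, which contains a charged $(2l-2)$-cluster, and so on. It therefore contains a point $x_0$ whose $j$-cluster has total charge $\nu_j\neq0$, hence $|\nu_j|\ge1$, for every $l<j\le2l$. Define
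\[
\delta_j=2^{-j}\sum_{x\in Z:\ \rho(x-x_0)\le2^{j+1}}|n_x|\,\rho(x-x_0).
\]
Summing a geometric series for each $x$ gives $\sum_j\delta_j\le4\sum_Z|n_x|<4l/\Gamma$. So at least $l/2$ of the values $l<j\le2l$ have $\delta_j\le8/\Gamma\le1$.

Take such a $j$. Every point of $Z$ within distance $2^{j+1}$ of $x_0$ is then within distance $2^j$ of it. These points therefore form exactly the $j$-cluster of $x_0$.

Now take any of the at most $v_j$ sites $z$ with $\psi_j(x_0-z)\ne0$. Both $z$ and the support of $\psi_j(\cdot-z)$ lie within $2^j$ of $x_0$. By (\ref{ta}) they lie in $\Omega_k$, because $(l+1)4^l<2^k/4$ for large $l_0$. From (\ref{tb}),
\[
\Big|\sum_x\psi_j(x-z)\,n_x-\psi_j(x_0-z)\,\nu_j\Big|\le C\delta_j .
\]
The triangle inequality in $\ell^2$ over these sites $z$ gives
\[
\Big(\frac1{v_j}\sum_{z\in\Omega_k}\Big|\sum_x\psi_j(x-z)n_x\Big|^2\Big)^{1/2}\ge\sqrt c-\frac{8C}\Gamma ,
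\]
with the constants $c$ and $C$ of (\ref{tb}). Choose $\Gamma\ge8/c$ so large that the right side is at least $\sqrt c/2$. Then $Q_{\Omega_k}(n)\ge(\Gamma/l)(l/2)(c/4)\ge1$, a contradiction. This proves (\ref{gap}).

\subsubsection{Force and curvature in one box}

Let $5l\le k\le J$, and drop the subscript $\Omega=\Omega_k$. Fix a component $\alpha$ and put
\[
e=\psi_k\hat e_\alpha,\qquad\mathcal E=(e,Ae)\le Cv_k^{1/2},\qquad\zeta_t=(e,\nabla F_t).
\]
The variance
\begin{equation}
s(t)=\E\,\zeta_t^2=\sum_nm_n(n,e)^2e^{-tQ(n)}
\end{equation}
is continuous and nonincreasing. Separating the terms with $Q\ge1$ and using (\ref{gap}) on the others,
\begin{equation}\label{decay}
s(1)\le\tfrac12s(0)+2^{-k}w\,v_k .
\end{equation}

We now show that this decay requires curvature. The matrix $M=A-\nabla^2F_t$ is positive semidefinite, and $U^T\nabla\zeta_t=U^TAe-U^TMe$. For a unit vector $y$ we have $(Uy,AUy)\le\kappa$ and $(Uy,MUy)\le\kappa+\gamma(t)$. The Cauchy--Schwarz inequality for the forms $A$ and $M$ gives
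\begin{equation}\label{cs}
|U^T\nabla\zeta_t|\le(\kappa+\gamma(t))^{1/2}\big[\mathcal E^{1/2}+(e,Me)^{1/2}\big].
\end{equation}
The susceptibility $(e,Me)=\mathcal E-(e,\nabla\zeta_t)$ can be very large near shocks. However, $\zeta_t^2\,(e,\nabla\zeta_t)$ is a derivative of the periodic function $\zeta_t^3/3$ and averages to zero. Hence
\begin{equation}
\E\big[\zeta_t^2\,(e,Me)\big]=\mathcal E\,s(t).
\end{equation}
Multiplying (\ref{cs}) by $|\zeta_t|$, averaging, and using Cauchy--Schwarz again, we find
\begin{equation}\label{L1}
\E\big|U^T\nabla(\zeta_t|\zeta_t|)\big|\le4\big[\mathcal E\,s(0)\,(\kappa+h_k(t))\big]^{1/2}.
\end{equation}

Let $\theta'=\theta+\sqrt{2t}\,UY$, and include $Y$ in the average. The Fourier expansion gives
\[
\E[\zeta_t(\theta')-\zeta_t(\theta)]^2=2[s(t)-s(2t)].
\]
For any periodic $C^1$ function $G$ we have $\E|G(\theta')-G(\theta)|\le\sqrt{2t}\;\E|U^T\nabla G|$. To see this, integrate along the segment from $\theta$ to $\theta'$; at fixed $Y$ each point of the segment is uniformly distributed. Apply this to $G=\zeta_t|\zeta_t|$, and use $(y-y')^2\le2\big|\,y|y|-y'|y'|\,\big|$ for real $y,y'$. With (\ref{L1}),
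\begin{equation}
s(t)-s(2t)\le C\big[t\,\mathcal E\,s(0)\,(\kappa+h_k(t))\big]^{1/2}.
\end{equation}

Integrate this with $dt/t$ over $(0,1)$. The left side gives $s(0)\ln2-\int_1^2s\,dt/t$, which is at least $[s(0)-s(1)]\ln2$. On the right side, H\"older's inequality gives
\[
\int_0^1t^{-1/2}(\kappa+h_k)^{1/2}dt\le\Big(\int_0^1t^{-5/6}dt\Big)^{3/4}\Big(\int_0^1t^{1/2}(\kappa+h_k)^2dt\Big)^{1/4}\le C(\kappa+H_k)^{1/2}.
\]
Combining with (\ref{decay}) and solving for $s(0)$,
\[
s(0)\le C\mathcal E(\kappa+H_k)+C2^{-k}w\,v_k .
\]
Now sum over $\alpha$ and divide by $v_k$. For $k\ge5l$, Eq.~(\ref{kappa}) gives $\kappa v_k^{-1/2}\le C2^{-k/10}$. Thus $g_k\le CH_kv_k^{-1/2}+C2^{-k/10}$. By (\ref{gk}) the last term may be replaced by $C\min\{w^{2/3},2^{-k/10}\}$, which is at most $Cw^{1/2}2^{-k/40}$. We arrive at
\begin{equation}\label{onebox}
g_k^2\le C\,\frac{H_k^2}{v_k}+C\,w\,2^{-k/20}.
\end{equation}

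\subsubsection{The sum over scales}

The last step is to show that
\begin{equation}\label{budget}
\sum_{k=1}^J\frac{H_k^2}{v_k}\le C\eta .
\end{equation}
One large eigenvalue must not be counted at many scales. We therefore keep only the part of the spectrum above a threshold, and raise the threshold with the scale. For a symmetric matrix $X$ with eigenvalues $x_i$, and for $\tau\ge0$, let
\begin{equation}\label{Phi}
\Phi_\tau(X)=\sum_i(x_i-\tau)_+^2=\min_{X'\le\tau}\mathrm{Tr}\,(X-X')^2 .
\end{equation}
This is the squared distance to a convex set, and so is convex in $X$.

Fix $t$, and split $X_{\Omega_k}$ into blocks labelled by the children $\Omega^i$ of $\Omega_k$. Restrict $X'$ in (\ref{Phi}) to block diagonal matrices. This bounds $\Phi_\tau(X_{\Omega_k})$ by the sum of $\Phi_\tau$ over the diagonal blocks, plus the sum of the squares of all entries in the other blocks.

The $i$th diagonal block is $X_{\Omega^i}$, averaged over the noise of the other children. By convexity and the uniformity of $\theta$, this averaging cannot increase $\E\Phi_\tau$. Hence $P_k(\tau)=v_k^{-1}\E\Phi_\tau(X_{\Omega_k})$ obeys
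\begin{equation}\label{rec}
P_k(\tau)\le P_{k-1}(\tau)+O_k,\qquad
O_k=\frac1{v_k}\sum_nm_n\,e^{-tQ}\sum_iQ_i(Q-Q_i),
\end{equation}
where $Q_i=Q_{\Omega^i}(n)$ and $Q=\sum_iQ_i$.

Choose $\tau_0=0$ and $\tau_k=\max\{\tau_{k-1},h_k(t)\}$. The function $y\mapsto(y-\tau_{k-1})_+^2-(y-\tau_k)_+^2$ is nonnegative and convex, and vanishes for $y\le0$. Keeping only the largest eigenvalue and using Jensen's inequality, then (\ref{rec}),
\[
\frac{(\tau_k-\tau_{k-1})^2}{v_k}\le P_k(\tau_{k-1})-P_k(\tau_k)\le P_{k-1}(\tau_{k-1})-P_k(\tau_k)+O_k .
\]
The terms in $P$ on the right telescope when summed over $k$. Moreover, since $h_k\le\tau_k$,
\[
\frac{h_k}{v_k^{1/2}}\le\sum_{j=1}^k2^{-D(k-j)/2}\;\frac{\tau_j-\tau_{j-1}}{v_j^{1/2}} .
\]
Young's convolution inequality then gives
\begin{equation}\label{fixedt}
\sum_{k=1}^J\frac{h_k(t)^2}{v_k}\le C\Big[P_0(0)+\sum_{k=1}^JO_k\Big],\qquad
P_0(0)\le\sum_nm_nQ_{\Omega_0}^2e^{-tQ_{\Omega_0}} .
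\end{equation}

We integrate (\ref{fixedt}) with the weight $t^{1/2}$, using $\int_0^1t^{1/2}e^{-tQ}dt\le C(1+Q)^{-3/2}$. Let $\omega(Q)=Q(1+Q)^{-1/2}$. The mean value theorem gives
\[
\sum_i\omega(Q_i)-\omega(Q)=\sum_iQ_i\big[(1+Q_i)^{-1/2}-(1+Q)^{-1/2}\big]\ge\frac{\sum_iQ_i(Q-Q_i)}{2(1+Q)^{3/2}} .
\]
In terms of $I_k=v_k^{-1}\sum_nm_n\,\omega(Q_{\Omega_k}(n))\ge0$, we therefore have
\[
\int_0^1t^{1/2}O_k\,dt\le C(I_{k-1}-I_k),\qquad\int_0^1t^{1/2}P_0(0)\,dt\le CI_0 .
\]
The sum over $k$ telescopes again, and $I_0\le\eta$ by (\ref{eta}). This proves (\ref{budget}).

Summing (\ref{onebox}) over $5l\le k\le J$ and using (\ref{budget}) proves the flow inequality (\ref{flow}).

\subsection{Decay of the disorder and displacements in $d=4$}\label{sec:d4}

Set $g_k=0$ outside $k_0\le k\le J$, so that (\ref{flow}) holds for every $l\ge l_0$. Let $S_l=\sum_{l<j\le2l}g_j$. By Cauchy--Schwarz and (\ref{flow}),
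\begin{equation}
S_{5l}^2\le5l\sum_{k\ge5l}g_k^2\le C(w+S_l).
\end{equation}
Both $w$ and $S_{l_0}$ are bounded by constants, whatever the disorder. By induction $S_l\le C$ for $l=l_0,5l_0,25l_0,\dots$. Inserting this in (\ref{flow}) gives $\sum_{k\ge l}g_k^2\le C/l$, first for $l=5l_0,25l_0,\dots$ and hence for all $l\ge1$.

For $k\le5l_0$ the definition (\ref{gk}) gives $g_k\le Cv_kw\le Cw$. So (\ref{flow}) with $l=l_0$ also gives $\sum_kg_k^2\le Cw$. Altogether,
\begin{equation}\label{free}
\sum_{k\ge l}g_k^2\le C\min\{w,1/l\}.
\end{equation}
By Cauchy--Schwarz, $\sum_{k\le l}g_k\le C\sqrt{wl}$ and $S_l\le C$ for all $l$. We use the first bound up to $l\simeq1/w$, and the second on each later doubling of $l$. This gives
\begin{equation}\label{sum}
\sum_{k\le J}g_k\le C\ln\big(1+\sqrt{wJ}\big).
\end{equation}

We now specialize to case I. Fix a smooth function $\chi\ge0$, not identically zero, supported in $[\frac13,\frac23]^d$. Let $\chi_k(x)=\chi(2^{-k\beta_1}x_1,\dots,2^{-k\beta_d}x_d)$. For $k\ge k_0$, with $k_0$ large,
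\begin{equation}\label{chihat}
|\hat\chi_k(q)|\ge c\,v_k\qquad\text{on}\qquad\mathcal R_k=\{q:|q_i|\le2^{-k\beta_i}\}.
\end{equation}
Indeed, on the support of $\chi_k$ the phase $q\cdot x$ differs from its central value by at most $d/6\le2/3$.

Take $\psi_k=\chi_k$. Conditions (\ref{ta}) and (\ref{tb}) are immediate. Parseval's identity gives $\int_q|q|^2|\hat\chi_k|^2\le C4^{-k}v_k$, which is (\ref{tc}) for $d=4$.

For $x\neq0$ put $J=\lfloor\log_2\rho(x)\rfloor$. The momenta outside $\mathcal R_{k_0}$ contribute at most $C(T+w)$ to (\ref{Bq}). Divide the others into shells $\mathcal R_k\setminus\mathcal R_{k+1}$. On the $k$th shell $a\ge cv_k^{-1/2}$, while on $2\mathcal R_k$ we have $a\le Cv_k^{-1/2}$. If the shell is not empty, $2\mathcal R_k$ contains a fraction at most $C/v_k$ of all momenta.

The thermal term of the $k$th shell is thus at most $CTv_k^{-1/2}$, which is summable. For $k\le J$, Eq.~(\ref{chihat}) gives $a^{-2}\le C|\hat\psi_k|^2/v_k$ on the shell, so its disorder term is at most $Cg_k$. For $k>J$ we use $|1-e^{iqx}|^2\le C4^{J-k}$ and (\ref{fejer}), which bound the disorder term by $C4^{J-k}w^{2/3}$. Hence
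\begin{equation}\label{Bsum}
\tilde B(x)\le CT+Cw^{2/3}+C\sum_{k\le J}g_k .
\end{equation}
Since $w\le CW$ and $W\le1$, the middle term is at most $C\ln(1+\sqrt{W\ln2})$. With (\ref{sum}), this proves the theorem in case I.

\section{Physical systems with non-local elasticity}\label{sec:phys}

\subsection{Charge density waves}

For a two-dimensional charge density wave, the Coulomb interaction adds a term proportional to $|q|$ to the local stiffness \cite{CGL}. The total kernel is comparable to $|q|$ over the whole Brillouin zone, which is case II.

We again take $\psi_k=\chi_k$, now with $v_k=4^k$. The Cauchy--Schwarz inequality gives
\[
\int_q|q|\,|\hat\chi_k|^2\le\Big(\int_q|\hat\chi_k|^2\Big)^{1/2}\Big(\int_q|q|^2|\hat\chi_k|^2\Big)^{1/2}\le C2^{-k}v_k=Cv_k^{1/2},
\]
so (\ref{test}) holds. The kernel on the $k$th shell is again of order $v_k^{-1/2}$. The derivation of (\ref{Bsum}) therefore applies unchanged, and proves the theorem in case II.

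\subsection{Vortex lattice}

For the vortex lattice $N=2$ and $\mathcal L$ is triangular. We take the regime of Ref.~\cite{CGL} in which $c_{11}$ and $c_{66}$ are constant and the single vortex line tension is neglected. The tilt modulus keeps its screened form
\begin{equation}
c_{44}=\frac{B^2/4\pi}{1+\lambda^2k_\perp^2/\epsilon^2+\lambda^2k_z^2}.
\end{equation}
Here $B$ is the induction, $\lambda$ the penetration depth and $\epsilon$ the anisotropy. Measure transverse lengths in units of the vortex spacing $a_0$, and lengths along the field in units of $\epsilon a_0$. Then $k_\perp=p/a_0$, $k_z=q_z/\epsilon a_0$, and
\[
c_{44}k_z^2=\frac{B^2}{4\pi\lambda^2}\,\frac{q_z^2}{\mu^2+|q|^2},\qquad\mu=\frac{\epsilon a_0}\lambda .
\]
The two eigenvalues of the elastic matrix are $c_{66}k_\perp^2+c_{44}k_z^2$ and $c_{11}k_\perp^2+c_{44}k_z^2$. Both are comparable to the kernel of case III. The ratios of the moduli enter only through $A_\pm$.

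A plain bump does not satisfy (\ref{tc}) uniformly in $\mu$, because tilts with small $p$ are very stiff. We use instead
\begin{equation}\label{psivl}
\psi_k=-4^k\,\nabla_\perp^2\chi_k ,
\end{equation}
where $\nabla_\perp^2$ is the transverse lattice Laplacian. The Appendix verifies (\ref{test}) for this choice and shows that (\ref{Bsum}) holds again. With (\ref{sum}), this proves the theorem in case III. In physical units the bound covers the entire dispersive window
\begin{equation}
|r|\le\lambda/\epsilon,\qquad|z|\le\lambda^2/(\epsilon a_0),
\end{equation}
with constants that do not grow with the size of the window.

\subsection{Physical discussion}

Equation (\ref{free}) shows that $g_k\to0$, and that the mean of $g_k$ over $l<k\le2l$ is at most $C/l$. This is the rate given by the one-loop FRG, but here it holds from any initial disorder. Within the elastic theory, no fixed point with a finite renormalized pinning force can therefore be reached at $D_c$. This includes the two-component vortex lattice, for which Ref.~\cite{CGL} used only the variational approximation.

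The coefficient of $\ln\ln|x|$ in our bound is independent of the disorder and of $T$. Multiplying $A$ by a constant is equivalent to rescaling $V$ and $T$. The coefficient can thus also be taken independent of the overall stiffness. It may depend on ratios of moduli, as the FRG amplitude of the triangular lattice does \cite{EBN}.

At weak disorder, (\ref{main}) also bounds the crossover length. The frozen part of $\tilde B$ is at most $C\sqrt{W\ln(2+\rho)}$. It stays below a given number $\delta$ as long as $\ln(2+\rho)\le c\,\delta^2/W$. For a single harmonic of variance $W_0$ and a stiffness $c_{\rm el}$, restoring units gives $W\propto K_0^4W_0/c_{\rm el}^2$. Displacements thus remain small compared with the period up to a length exponential in $c_{\rm el}^2/K_0^4W_0$. This is the form of the Larkin length obtained in Ref.~\cite{CGL}.

\section{Conclusions}\label{sec:conc}

We have proved that displacements in a pinned periodic medium at $D_c$ grow at most as $\log\log x$. The result covers local elasticity in $d=4$, the Coulomb charge density wave in $d=2$ and the dispersive vortex lattice in $d=3$, at every temperature and disorder strength. The proof uses only the periodicity of the free energy in the random phases, translation invariance, and the bound $\nabla^2F\le A$. It makes no assumption about metastable states or replica symmetry breaking.

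As in Ref.~\cite{CGL}, the model has no dislocations and omits the long wavelength part of the disorder. The order of the bound agrees with the prediction (\ref{cgl}), but a matching lower bound is not proved here. A bound on the variance also does not by itself determine the decay of translational order. That would require control of the full distribution of displacements.

\appendix
\section{Momentum sums for the vortex lattice}

Write $\ell=2^k$, so that $v_k=\ell^4$. Since $\chi$ is smooth and its transverse Laplacian is not identically zero, the functions (\ref{psivl}) satisfy (\ref{ta}) and (\ref{tb}) for large $k_0$. Their transforms obey
\begin{equation}\label{psihat}
c\,\ell^2|p|^2|\hat\chi_k|\le|\hat\psi_k|\le\ell^2|p|^2|\hat\chi_k| .
\end{equation}
Each transverse difference of $\chi_k$ brings a factor $1/\ell$, and each difference along $z$ a factor $1/\ell^2$. Using $a\le|p|^2+q_z^2/|p|^2$ and Parseval's identity,
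\[
\int_qa\,|\hat\psi_k|^2\le\ell^4\int_q\big(|p|^6+|p|^2q_z^2\big)|\hat\chi_k|^2\le C\ell^{-2}v_k=Cv_k^{1/2}.
\]
This is (\ref{tc}), uniformly in $\mu$.

Let $J=\lfloor\log_2\rho(x)\rfloor$ and $J'=\lfloor\log_2(1/\mu)\rfloor\ge J$. Because $L\ge\mu^{-2}$, the box $\Omega_{J'}$ fits in $\Lambda$. We use the definition and bound (\ref{gk}) for all $k_0\le k\le J'$. From (\ref{cases}),
\begin{equation}\label{inva}
\frac1{a(q)}\le1+\frac{\mu^2+|p|^2}{|p|^4+q_z^2}.
\end{equation}
The momenta outside $\mathcal R_{k_0}$ therefore contribute at most $C(T+w)$ to (\ref{Bq}). The others fall into two ranges.

\emph{Dispersive range.} Consider the shell $\mathcal R_k\setminus\mathcal R_{k+1}$ with $k_0\le k\le J'$, so that $\mu\ell\le1$. Since $L\ge\ell^2$, the set $2\mathcal R_k$ contains a fraction at most $C\ell^{-4}$ of all momenta. On the shell, (\ref{inva}) gives $1/a\le C\ell^2$. The thermal term is thus at most $CT\ell^{-2}$, which is summable. Equation (\ref{inva}) also gives
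\begin{equation}\label{three}
a^{-2}\le C\big[1+\ell^8|p|^4+\ell^8\mu^4\big].
\end{equation}
The first term of (\ref{three}) contributes at most $Cw$ over all shells together.

By (\ref{chihat}) and (\ref{psihat}), the second term is at most $C|\hat\psi_k|^2/v_k$. It contributes at most $Cg_k$ for $k\le J$. For $J<k\le J'$ we have $|q\cdot x|\le3\rho(x)/\ell$, and it contributes at most $C4^{J-k}w^{2/3}$.

For the third term, note that $a\le C(\ell^{-2}+\ell^{-4}\mu^{-2})\le C\ell^{-4}\mu^{-2}$ on $2\mathcal R_k$. By (\ref{fejer}) its contribution is at most
\[
C\ell^8\mu^4\big(w\,\ell^{-8}\mu^{-2}\big)^{2/3}=Cw^{2/3}(\mu\ell)^{8/3}.
\]
The sum of this over $k\le J'$ is at most $Cw^{2/3}$.

\emph{Screened range.} The remaining momenta have $|p_1|,|p_2|\le\mu$ and $|q_z|\le\mu^2$. There $a\ge\frac14(|p|^2+q_z^2/\mu^2)$, while $a\le|p|^2+q_z^2/\mu^2$ everywhere. Divide them into the shells
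\[
r/2<\max\{|p_1|,|p_2|,|q_z|/\mu\}\le r,\qquad r=\mu,\ \mu/2,\ \mu/4,\dots
\]
On such a shell $a\ge cr^2$, and $|q\cdot x|\le3r/\mu$ because $\rho(x)\le1/\mu$.

A shell that is not empty has $r\ge2\pi/L$. The doubled rectangle around it then contains a fraction at most $Cr^2(r\mu+1/L)\le Cr^2\mu^2$ of all momenta, and there $a\le Cr^2$. The thermal term of the shell is thus at most $CTr^2$. By (\ref{fejer}), its disorder term is at most
\[
C\,(r/\mu)^2\,r^{-4}\,\big(w\,r^4\mu^2\big)^{2/3}=Cw^{2/3}(r/\mu)^{2/3}.
\]
Both are summable over $r$. Adding all contributions gives (\ref{Bsum}).

\end{document}
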